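\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\divv}{\operatorname{div}}

\newenvironment{Proof}{\par\noindent{\sc Proof:}}%
   {\hspace*{\fill}\nobreak$\Box$\par\medskip}
\newenvironment{ProofOf}[1]{\par\noindent{\sc Proof of #1:}}%
   {\hspace*{\fill}\nobreak$\Box$\par\medskip}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
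\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Example}[Proposition]{Example}

\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}
\title[Conductors and congruences over function fields]
{On conductors and congruences of elliptic curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over the function field of a complex curve of genus $g$ the
number of non-isotrivial semistable elliptic curves with a given conductor
is bounded in terms of $g$ alone. We also bound, in terms of $g$ alone, the
number of non-constant $j$-invariants of curves that are $n$-congruent to a
given non-isotrivial elliptic curve for at least one $n \ge 7$. Over $\Q(T)$
the second bound is therefore an absolute constant. Neither bound involves
the number of places of bad reduction or a Mordell-Weil rank.
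\end{abstract}

\maketitle

\section{Introduction}

An {\em $n$-congruence} between elliptic curves $E$ and $E'$ is an
isomorphism of Galois modules $E[n] \cong E'[n]$. For $n \le 5$ every
elliptic curve belongs to an infinite family of $n$-congruent curves
\cite{RS}, \cite{Si}. For $n \ge 7$ the curves $n$-congruent to $E$
correspond to rational points on twists of $X(n)$, which has genus at least
$3$. Following a question of Mazur \cite{Ma}, one expects such congruences to
be rare, and to be rare uniformly in $E$.

Some do exist, even in families. Halberstadt and Kraus \cite{HK} found
infinitely many $6$-tuples of $7$-congruent curves over $\Q$. Fisher \cite{F}
computed the twists of $X(9)$ and $X(11)$, and gave non-isogenous
$n$-congruent pairs over $\Q(T)$ for $n=7,9,11$. He later did the same for
$n=13$ \cite{F13}. His search over $\Q$ in \cite{F} produced a few triples for
$n=9$ and none for $n=11$. This raises the question of how many curves can be
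congruent to a given one.

In this paper we show that over a complex function field, and so over
$\Q(T)$, the number is uniformly bounded. For large primes $n$ this follows
from the theorem of Bakker and Tsimerman \cite{BT} that $n$-congruent
non-isotrivial curves are isogenous; see also \cite{Sa} for semistable curves
and large composite $n$. These results do not apply at the levels where the
examples occur.

Our proof uses only one property of congruent curves, namely that they have
nearly the same places of bad reduction. We show that these places already
determine the $j$-invariant up to a bounded number of possibilities. So our
main result is a uniform version of the Shafarevich finiteness theorem. It
may be compared with the following.
\begin{itemize}
\item Evertse's bound for the unit equation \cite{Ev}, applied to the
Legendre parameter, bounds the number of non-isotrivial elliptic curves with
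good reduction outside a set $S$. The bound is exponential in $|S|$. The
uniform bounds of Caporaso \cite{Cap} and Heier \cite{He} for curves of higher
genus also grow with $|S|$.
\item Over $\Q$ the number of elliptic curves of conductor $N$ is
conjectured to be $O(N^\eps)$; see Brumer and Silverman \cite{BS}.
\item Caporaso, Harris and Mazur \cite{CHM} and Abramovich \cite{Ab} deduced
uniform bounds for rational and integral points from the conjectures of Lang
and Vojta. The geometric Lang conjecture has recently been announced; see
\cite{Ent} for surfaces and the statement in \cite[Theorem 3.4]{St}. With the
method of \cite{CHM} it should give a uniform bound for the twists of $X(n)$
when $n$ is fixed. The statement announced does not concern integral points,
and we do not use it.
\end{itemize}

Our method depends on differentiating rational points. It says nothing about
the corresponding questions over number fields, and it does not give explicit
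constants.

In Section~\ref{sec:statres} we state our results, all of which follow from a
theorem about maps from a curve to $\PP^1$. In Section~\ref{sec:generic} we
suppose that this theorem fails and form a generic counterexample. We show in
Section~\ref{sec:ode} that it satisfies a differential equation. The
logarithmic gain used there is that of Green and Griffiths \cite{GG} and
Demailly \cite{De}. We exploit it through a determinant, as in \cite{BP}, and
our local estimate is related to the hidden derivative method of
\cite{BCPZZ}. In Section~\ref{sec:linsys} we construct linear systems of large
degree and small height from regular functions on a jet space. Such functions
were introduced into Diophantine geometry by Buium \cite{Bu}. In
Section~\ref{sec:surface} we use these linear systems to put many
counterexamples on one surface, and obtain a contradiction to a theorem of
Bogomolov. The applications are deduced in Section~\ref{sec:ell}. Finally in
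Section~\ref{sec:ex} we give examples showing why the hypotheses are needed.

\subsection{Admissible functions}

Let $B$ be a smooth projective connected complex curve of genus $g$, and let
$K = \C(B)$. We identify a point $v \in B$ with its normalised valuation. The
degree of $f \in K$ is the degree of the map $f : B \to \PP^1$, and $e_v(f)$
is its ramification index at $v$.

Let $D = \{a_1, \ldots, a_s\}$ be a set of $s$ points of $\PP^1(\C)$, and let
$m_1, \ldots, m_s \ge 2$ be integers with
\[ \kappa := \sum_{i=1}^s \Big(1 - \frac{1}{m_i}\Big) - 2 > 0. \]
Let $S$ be a finite subset of $B$.

\begin{Definition}
A non-constant function $f \in K$ is {\em admissible} if $e_v(f) \ge m_i$
whenever $v \notin S$ and $f(v) = a_i$.
\end{Definition}

These are the $S$-integral points of an orbifold in the sense of
Campana~\cite{Cam}. No condition at all is imposed at the places in $S$. An
admissible function satisfies
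\begin{equation}
\label{count}
\# \{ v \notin S : f(v) \in D \} \le (s-2-\kappa) \deg f.
\end{equation}

\subsection{Statement of results}
\label{sec:statres}

An elliptic curve over $K$ is {\em non-isotrivial} if its $j$-invariant is
non-constant. The conductor of a semistable curve is the sum of its places of
bad reduction.

\begin{Theorem}
\label{thm:cond}
For each $g \ge 0$ there is a constant $N_1(g)$ such that the following hold
for every curve $B$ of genus $g$ and every finite set $S \subset B$.
\begin{enumerate}
\item Up to $K$-isomorphism, at most $N_1(g)$ non-isotrivial semistable
elliptic curves over $K$ have $S$ as their set of bad places.
\item The non-isotrivial elliptic curves over $K$ that have $S$ as their set
of bad places, and have no fibre of type ${\rm I}_0^*$, have at most $N_1(g)$
different $j$-invariants.
\end{enumerate}
\end{Theorem}

\begin{Theorem}
\label{thm:cong}
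For each $g \ge 0$ there is a constant $N_2(g)$ with the following property.
Let $B$ have genus $g$ and let $E/K$ be a non-isotrivial elliptic curve. Then
the non-isotrivial elliptic curves over $K$ that are $n$-congruent to $E$ for
at least one $n \ge 7$ have, in total, at most $N_2(g)$ different
$j$-invariants.
\end{Theorem}

The congruences are not required to respect the Weil pairing. A congruence
over $\Q(T)$ remains one over $\C(T)$, so the bound $N_2(0)$ holds over
$\Q(T)$.

\begin{Theorem}
\label{thm:abc}
There is an absolute constant $N_3$ such that, up to scaling, at most $N_3$
triples of coprime polynomials $a,b,c \in \C[T]$, not all constant, satisfy
$a+b=c$ and have a given set of roots for $abc$.
\end{Theorem}

All three are consequences of the next theorem.

\begin{Theorem}
\label{thm:main}
Let $\eps > 0$. The number of admissible functions $f$ with
$\deg f \ge \eps |S|$ is bounded in terms of $g$, $\eps$ and
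$m_1, \ldots, m_s$ only.
\end{Theorem}

\subsection{Introductory example: the case of bounded $|S|$}

If the bound is allowed to depend on $|S|$ then Theorem~\ref{thm:main} follows
from a standard rigidity argument.

\begin{Lemma}
\label{lem:rigid}
\begin{enumerate}
\item If $f$ is admissible then $\kappa \deg f \le 2g-2+|S|$.
\item The number of admissible functions is bounded in terms of $g$, $|S|$ and
$m_1, \ldots, m_s$.
\end{enumerate}
\end{Lemma}
\begin{Proof}
(i) The Riemann-Hurwitz formula gives
$(s-2) \deg f \le 2g-2 + |f^{-1}(D)|$. Now use~(\ref{count}).

(ii) By (i) the admissible functions form a constructible subset of a variety.
If this set is infinite then it contains a one-parameter family in which the
ramification indices above $D$ are constant, as are the orders of contact with
each $a_i$ at each point of $S$. Differentiating at a general parameter gives
a non-zero section of $f^* T_{\PP^1}$. At $v \in f^{-1}(D)$ it vanishes to
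order at least $e_v(f)-1$, and to order at least $e_v(f)$ if $v \in S$.
By~(\ref{count}) it has at least $(2+\kappa)\deg f$ zeros, whereas
$f^*T_{\PP^1}$ has degree $2 \deg f$. So the set is finite. The triples
$(B,S,D)$ vary in a family of finite type, and the finite fibres of a
constructible family have bounded size.
\end{Proof}

The same deficit $\kappa \deg f$ will produce the final contradiction in
Section~\ref{sec:bog}.

\section{A generic admissible function}
\label{sec:generic}

From here to the end of Section~\ref{sec:surface} we suppose that
Theorem~\ref{thm:main} is false for some $g$, $\eps$ and $m_1, \ldots, m_s$.
So for each $\nu \ge 1$ there is a triple $(B_\nu,S_\nu,D_\nu)$ with at least
$\nu$ admissible functions of degree at least $\eps|S_\nu|$. We usually omit
the index $\nu$, and we write $h = |S|$. By Lemma~\ref{lem:rigid}(ii) we have
$h \to \infty$ as $\nu \to \infty$. Constants are always independent of $\nu$,
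and may depend on $g$, $\eps$ and the $m_i$.

We make some choices for each $\nu$. After a M\"obius transformation we have
$\infty \notin D$. We pick a point $o \in B$ and write $\CL(n)$ for the space
of functions that are regular away from $o$ and have a pole of order at most
$n$ at $o$. By Riemann-Roch there is a non-zero rational vector field
$\partial$ on $B$, regular away from $o$, with a pole of order at most $3g$ at
$o$. It has at most $g+2$ zeros, counted with multiplicity. Let $\omega$ be
the rational $1$-form with $\omega(\partial) = 1$, and let $S_0$ consist of
$o$ and the zeros of $\partial$. Enlarging $S$ and halving $\eps$, we may
assume $S_0 \subset S$. For large $\nu$ the functions under consideration then
satisfy
\begin{equation}
\label{degs}
\eps h \le \deg f \le 2h/\kappa.
\end{equation}
We also pick a non-zero $Z \in \CL(h+g)$ vanishing on $S \setminus \{o\}$.

We now pass to an ultraproduct, a device used for a different uniformity
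problem in \cite{LY}. Fix a non-principal ultrafilter on the set of indices.
``Almost all $\nu$'' means all $\nu$ in some member of this ultrafilter. Let
$\F$ be the subfield of the ultraproduct of the $K_\nu$ consisting of the
classes of sequences $(u_\nu)$ with $\deg u_\nu = O(h_\nu)$. It is a
differential field with derivation $\partial$, and it contains $Z$ and the
$a_i$. Any finite collection of varieties, maps and divisors over $\F$, with
finitely many relations between them, gives a corresponding collection over
$K_\nu$ for almost all $\nu$.

The sequences of admissible functions satisfying~(\ref{degs}) define an
infinite subset of $\F$. Give it the topology whose closed sets are the common
zeros of differential polynomials over $\F$. This topology is Noetherian by
the Ritt-Raudenbush basis theorem \cite{Ka}, so there is an infinite
irreducible component $\Sigma$. The differential polynomials vanishing on
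$\Sigma$ form a prime differential ideal
$I \subset \F[x, \partial x, \partial^2 x, \ldots]$. Let $\LL$ be the field of
fractions of the quotient. Since $\Sigma$ is infinite, $x$ is transcendental
over $\F$.

By a {\em general} $f \in \Sigma$ we mean one in a suitable non-empty open
subset. If $\phi \in \LL$ is non-zero then $\phi(f) \in \F$ is defined and
non-zero for general $f$, and $(\partial \phi)(f) = \partial(\phi(f))$.
By~(\ref{degs}) there is a constant $C_\phi$, independent of $f$, such that
\begin{equation}
\label{degphi}
\deg \phi(f) \le C_\phi h \quad \text{ for almost all } \nu.
\end{equation}

\section{A differential equation}
\label{sec:ode}

In this section we prove

\begin{Proposition}
\label{prop:ode}
The ideal $I$ is non-zero. Hence $\LL$ is a finitely generated field extension
of $\F$.
\end{Proposition}

The second statement follows from the first by repeatedly differentiating an
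element of $I$ of least order and, subject to this, least degree.

We use two integer parameters $k$ and $M$. We take $k$ large, then $M$ large
in terms of $k$, and then $\nu$ large. Put $W = kM$.

\subsection{Counting monomials}

For $l \in \Z_{\ge 0}^k$ we write $|l| = \sum l_j$ and
$\wt(l) = \sum j l_j$. Let $V(y)$ be the number of $l$ with $\wt(l) \le y$,
and put $V = V(W)$. Comparison with volumes gives
$y^k \le (k!)^2 V(y) \le (y+k^2)^k$ for $y \ge 0$. So for $M \ge 2k^2$ we have
\begin{equation}
\label{decay}
V(W-y) \le 2V \exp(-y/M) \qquad (y \ge 0).
\end{equation}

Choose $l$ uniformly at random with $\wt(l) \le W$. As $M \to \infty$ the
vector $(jl_j/W)_j$ becomes uniformly distributed on the simplex
$\{X_j \ge 0, \, \sum X_j \le 1\}$. The $X_j$ have mean $1/(k+1)$, variance
less than $1/(k+1)^2$ and negative covariances. Since $|l|/M$ corresponds to
$k \sum X_j/j$, it follows that for large $M$
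\begin{equation}
\label{moments}
M \log k \le \operatorname{mean} |l| \le M(\log k + 1)
\quad \text{ and } \quad \operatorname{variance} |l| \le 2M^2.
\end{equation}

\subsection{Jet differentials}

We define a vector bundle $\EE$ on $\PP^1_\C$, whose sections are polynomials
in the indeterminates $\partial x, \ldots, \partial^k x$ with coefficients in
$\C(x)$. Put $\xi = \log(x-a_i)$ at the point $a_i$, put $\xi = 1/x$ at
$\infty$, and put $\xi = x$ at all other points. A basis for $\EE$ at each
point is given by the monomials $\prod_j (\partial^j \xi)^{l_j}$ with
$\wt(l) \le W$. By the chain rule the transition matrices are triangular, and
$\EE$ has a filtration with graded pieces
$\Omega^1_{\PP^1}(\log D)^{\otimes |l|}$, of degrees $(s-2)|l|$.

Fix $\eta>0$ with $(1+\eta)(s-2-\kappa) \le s-2-3\kappa/4$, and put
\[ \alpha = \lceil (s-2-\kappa/2) M \log k \rceil, \qquad
   \beta = (1+\eta) M \log k. \]
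Then
\begin{equation}
\label{gain}
\alpha - (s-2-\kappa)\beta \ge \tfrac{\kappa}{4} M \log k.
\end{equation}

Let $F \in H^0(\PP^1, \EE(-\alpha \infty))$ and let $f \in K$ be non-constant.
The following are immediate from the definition of $\EE$. At $v \notin S_0$
the function $F(f)$ has a pole of order at most $W$, and is regular unless
$f(v) \in D$. At $v \in S_0$ it has a pole of order at most $(3g+1)W$. If
$f(v) = \infty$ then these lower bounds for $v(F(f))$ improve by
$\alpha e_v(f)$.

\begin{Lemma}
\label{lem:space}
There is a subspace $\FF \subset H^0(\PP^1,\EE(-\alpha\infty))$ of dimension
$N \ge 4MV$ with the following property. If $F \in \FF$, $v \notin S_0$ and
$e_v(f) \le k$, then $F(f)$ has a pole of order at most $\beta$ at $v$.
\end{Lemma}
\begin{Proof}
By Riemann-Roch and~(\ref{moments}),
\[ h^0(\EE(-\alpha\infty)) \ge \sum_l \big( (s-2)|l| - \alpha + 1 \big)
   \ge \tfrac{\kappa}{2} MV \log k. \]
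Fix $i \le s$ and $n \le k$. Put $z = (x-a_i)^{1/n}$ and
$p_j = (\partial^j z)/z$. Then $p_j$ is $\frac1n \partial^j \log(x-a_i)$ plus
a polynomial of weight $j$ in the lower derivatives of $\log (x-a_i)$. So each
section has a unique expansion
\[ F = \sum_{r \ge 0} \,\, \sum_{\wt(l) \le W}
   c_{r,l} \, (x-a_i)^r p_1^{l_1} \cdots p_k^{l_k} \qquad (c_{r,l} \in \C). \]
We impose the conditions $c_{r,l} = 0$ for $nr < |l| - \beta$. If $f - a_i$
has a zero of order $n$ at $v \notin S_0$ then $z$ is a local parameter at
$v$, and each $p_j$ has at most a simple pole. The conditions then ensure that
$v(F(f)) \ge -\beta$.

Write $y_+ = \max(y,0)$. The total number of conditions, over all $i$ and $n$,
is at most
\[ s \sum_l \big( (1 + \log k)(|l| - \beta)_+ + k \big). \]
Using $(y-c)_+ \le y^2/c$ for $c>0$, and~(\ref{moments}), we see that the mean
of $(|l|-\beta)_+$ is at most $2M/(\eta \log k - 1)$. So there are $O(MV)$
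conditions, with implied constant independent of $k$ and $M$. The lemma
follows on taking $k$ large.
\end{Proof}

\subsection{A determinant}

Let $F_1, \ldots, F_N$ be a basis for $\FF$. The next lemma shows that poles
shared by many columns of the matrix $(F_a(f_b))$ largely cancel.

\begin{Lemma}
\label{lem:minor}
Let $v \notin S_0$ and $1 \le N' \le N$. Suppose that the functions
$f_1 - a_i, \ldots, f_{N'} - a_i$ all vanish to the same order $n \ge 1$ at
$v$. Then each $N' \times N'$ minor of $(F_a(f_b))$ has a pole at $v$ of order
at most $N'M(\log(N/N') + 3)$.
\end{Lemma}
\begin{Proof}
Choose an analytic parameter $t$ at $v$ with $\partial = d/dt$, and write
$f_b - a_i = t^n \exp(\gamma_b)$ with $\gamma_b$ holomorphic. Then
\[ \partial^j \log(f_b - a_i)
  = (-1)^{j-1} (j-1)! \, n \, t^{-j} + \partial^j \gamma_b. \]
Expanding $F_a$ in powers of $x - a_i$ we obtain a $t$-adically convergent
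series
\[ F_a(f_b) = \sum_{r \ge 0} \,\, \sum_{\wt(l) \le W} A_{a;r,l} \cdot
   \exp(r \gamma_b) \prod_j (\partial^j \gamma_b)^{l_j}. \]
Here $A_{a;r,l} \in \C[t,t^{-1}]$ is independent of $b$ and has valuation at
least $-(W - \wt(l) - r)$. The remaining factor is holomorphic and independent
of $a$. By the Cauchy-Binet formula the order of the pole of a minor is at
most the sum of the $N'$ largest of the numbers $(W - \wt(l) - r)_+$.
By~(\ref{decay}) the number of these that exceed an integer $y \ge 0$ is at
most
\[ \sum_{r \ge 0} V(W-y-r) \le 4MV \exp(-y/M) \le N \exp(-y/M). \]
So the order of the pole is at most
\[ \sum_{y \ge 0} \min \big(N', N \exp(-y/M)\big)
   \le N'(M \log(N/N') + 1) + N'(M+1), \]
which gives the result.
\end{Proof}

\begin{ProofOf}{Proposition~\ref{prop:ode}}
We claim that for large $\nu$ the determinant $\Delta = \det(F_a(f_b))$
vanishes for all admissible $f_1, \ldots, f_N$ satisfying~(\ref{degs}).
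Suppose it does not, and put $d_b = \deg f_b$. We bound $v(\Delta)$ from below
at every place.

The poles of the $f_b$ contribute $\alpha \sum d_b$ in total, and the places
in $S_0$ cost $O(NW)$.

At places outside $S$ we treat each column separately. By~(\ref{count}) and
Lemma~\ref{lem:space} the places with $f_b(v) \in D$ and $e_v(f_b) \le k$ cost
at most $(s-2-\kappa) \beta d_b$. There are at most $s d_b/k$ places with
$f_b(v) \in D$ and $e_v(f_b) > k$. Each costs at most $W$, giving $sMd_b$ in
all.

At $v \in S \setminus S_0$, let $\theta_{i,n} N$ be the number of columns with
$f_b(v) = a_i$ and $e_v(f_b) = n$. We expand $\Delta$ along these groups of
columns and apply Lemma~\ref{lem:minor}. Since
$\theta \log(1/\theta) \le n\theta + \exp(-n)$, the cost at $v$ is at most
\[ NM \sum_{i,n} \theta_{i,n} \big( \log(1/\theta_{i,n}) + 3 \big)
   \le M \sum_{b \, : \, f_b(v) \in D} e_v(f_b) + (s+3)NM. \]
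The sum of this over $v$ is at most $sM \sum d_b + (s+3)NMh$.

Combining these estimates with~(\ref{gain}) gives
\[ 0 = \sum_v v(\Delta) \ge
   M \Big( \frac{\kappa}{4} \log k - 2s \Big) \sum_b d_b - (s+3)NMh - O(NW). \]
We have $\sum d_b \ge \eps N h$. So the right hand side is positive if
$\eps(\frac{\kappa}{4} \log k - 2s) > s+4$ and $h$ is large. This proves the
claim.

With $k$ and $M$ now fixed, $N$ and the degrees of the $F_a$ are bounded
independently of $\nu$. So the $F_a$ define elements of
$\F(x)[\partial x, \ldots, \partial^k x]$, with denominators powers of
$\prod (x-a_i)$, that are linearly independent over $\F$. By the claim they
are linearly dependent as functions on $\Sigma$. Clearing denominators in a
dependence relation gives a non-zero element of $I$.
\end{ProofOf}

\section{Linear systems of small height}
\label{sec:linsys}

Applying $\partial$ to an element of $\CL(n)$ increases its degree by a bounded
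amount. On the other hand, applying $\partial$ in $\LL$ tends to increase the
orders of poles. The following proposition makes use of this difference.

\begin{Proposition}
\label{prop:linsys}
There are a positive integer $C_1$ and generators $z_1, \ldots, z_p$ for the
field $\LL$ over $\F$ with the following property. For every integer $q \ge 1$
there exist $\phi_0, \ldots, \phi_R \in \LL$, with $\phi_0 \not= 0$, such that
\begin{enumerate}
\item for $f \in \Sigma$ we have $\phi_i(f) \in \CL(C_1 h)$ for almost all
$\nu$,
\item the ratios $\phi_i/\phi_0$ generate $\LL$ over $\F$, and
\item for every non-archimedean absolute value on $\LL$ that is trivial on
$\F$,
\[ \max_i |\phi_i| \ge |\phi_0| \max(1, |z_1|, \ldots, |z_p|)^q. \]
\end{enumerate}
\end{Proposition}

Notice that $C_1$ does not depend on $q$. To construct the $\phi_i$ we put
$\ell = \prod m_i$ and $c_i = \ell(1 - 1/m_i)$. Then
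$\sum c_i = (\kappa+2)\ell$, and $\kappa \ell$ is a positive integer. Let
\[ y_0 = \frac{(Z \partial x)^\ell}{\prod_i (x-a_i)^{c_i}}
   \quad \text{ and } \quad y_i = (x-a_i) y_0 \quad (1 \le i \le s). \]
These are non-zero elements of $\LL$.

\begin{Lemma}
\label{lem:poly}
There is a constant $C$ such that for all $f \in \Sigma$ and all $i,j$ we have
$\partial^j y_i(f) \in \CL(Ch)$ for almost all $\nu$.
\end{Lemma}
\begin{Proof}
Let $v \not= o$ and $n = e_v(f)$. If $f(v) = a_i$ then
\[ v(y_0(f)) \ge \ell (v(Z) + n/m_i - 1). \]
This is non-negative, since $v(Z) \ge 1$ if $v \in S$ and $n \ge m_i$
otherwise. If $f(v) = \infty$ then
$v(y_0(f)) \ge n(\kappa+2)\ell - (n+1)\ell \ge n$. Therefore each $y_i(f)$ is
regular away from $o$. It has degree $O(h)$ by~(\ref{degs}). Each application
of $\partial$ increases the order of the pole at $o$ by at most $3g+1$, and
$h \to \infty$.
\end{Proof}

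Since $x = a_1 + y_1/y_0$, Proposition~\ref{prop:ode} shows that for some $r$
the elements $\partial^j y_i$ with $j \le r$ generate $\LL$ over $\F$. We take
these as $z_1, \ldots, z_p$.

\begin{Lemma}
\label{lem:growth}
For each $q \ge 1$ there is an integer $k$ with the following property. Let
$|\cdot|$ be a non-archimedean absolute value on $\LL$, trivial on $\F$, and
let $\rho = \max(1,|z_1|, \ldots, |z_p|)$. Then
$|\partial^j y_i| \ge \rho^q |y_i|$ for some $i$ and some $j \le k$.
\end{Lemma}
\begin{Proof}
Put $J = q(\ell+r+1)$ and $k = J(1 + \sum c_i) + 1$. Suppose the conclusion
fails. Then $\rho > 1$. Put $\sigma = \rho^{1/(\ell+r+1)}$ and
\[ \|\phi\|_n = \max_{j \le n} |\partial^j \phi| \, \sigma^{-j}. \]
This is a Gauss norm of the Taylor series $\sum (\partial^j \phi) t^j/j!$
truncated in degree $n$. In particular it is submultiplicative. Since
$|\partial^j y_i| < \sigma^J |y_i|$ for $j \le k$, the maximum defining
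$\|y_i\|_k$ is attained only at indices $j \le J$. We write $\|y_i\|$ for its
value. The usual proof of Gauss's lemma gives
\[ \Big\| y_0 \prod_{i=1}^s y_i^{c_i} \Big\|_{k-1}
   = \|y_0\| \prod_{i=1}^s \|y_i\|^{c_i}, \]
since the first coefficient of maximal size in the product has index at most
$k-1$.

Let $\mu = \max_{0 \le i \le s} \|y_i\|$, and relabel so that $y_1$ has the
least norm among $y_1, \ldots, y_s$. Any two of $y_0, \ldots, y_s$ span the
others over the constants, and so $\|y_i\| = \mu$ for $i \ge 2$. The
definition of $y_0$ may be rewritten as
\[ y_0 \prod_{i=1}^s y_i^{c_i} =
   Z^\ell y_0^{\kappa \ell} (y_0 \partial y_1 - y_1 \partial y_0)^\ell. \]
We have $\|Z\|_{k-1} = 1$ and $\|\partial y_i\|_{k-1} \le \sigma \|y_i\|$.
Hence
\[ \|y_0\| \, \|y_1\|^{c_1} \mu^{(\kappa+2)\ell - c_1}
   \le \sigma^\ell \, \|y_0\|^{(\kappa+1)\ell} \, \|y_1\|^\ell. \]
We cancel $\|y_0\| \, \|y_1\|^{c_1}$ and bound the remaining norms on the
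right by $\mu$. This gives $\mu \le \sigma^\ell$. But then
$|\partial^j y_i| \le \sigma^{\ell + r} < \rho$ for all $j \le r$, contrary to
the definition of $\rho$.
\end{Proof}

\begin{ProofOf}{Proposition~\ref{prop:linsys}}
With $k$ as in Lemma~\ref{lem:growth}, let the $\phi_i$ be the products
$z \prod_{i=0}^s \partial^{j_i} y_i$, where $z \in \{1,z_1, \ldots, z_p\}$ and
$0 \le j_i \le k$. We take $\phi_0 = \prod y_i$. Then (i) follows from
Lemma~\ref{lem:poly}, with any integer $C_1 \ge (s+2)C$. Part (ii) is clear,
and (iii) follows from Lemma~\ref{lem:growth}.
\end{ProofOf}

\section{An auxiliary surface}
\label{sec:surface}

Let $d \ge 1$ be the transcendence degree of $\LL$ over $\F$. In this section
we take $q$ large, then an integer $e$ large in terms of $q$, and then $\nu$ in
a suitable member of the ultrafilter. The numbered constants
$C_2, C_3, \ldots$ are positive and {\em independent of $q$ and $e$}.

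For $i \not= j$ we put
\[ \chi_{ij} = \frac{x-a_i}{x-a_j} \quad \text{ and } \quad
   u_{ij} = \frac{\partial \chi_{ij}}{\chi_{ij}}. \]
Let $X$ be a smooth projective variety over $\F$ with function field $\LL$, on
which the maps
\[ (\phi_0 : \ldots : \phi_R), \qquad (1:z_1: \ldots : z_p), \qquad
   (1:x), \qquad (1 : u_{12} : u_{13} : \ldots) \]
are morphisms. Let $\Lambda$, $A$, $A_x$ and $A_u$ be the pull backs of the
hyperplane classes. By Proposition~\ref{prop:linsys}(iii) the class
$\Lambda - qA$ is effective. The classes $A$, $A_x$, $A_u$ come from a model
that does not depend on $q$, and $A$ is big. So
$C_2 A - (s-2)A_x - A_u$ is effective for some integer $C_2$.

We choose a non-empty affine open set $U \subset X$ that avoids an effective
divisor in each of these two classes, and on which
$(\phi_0 : \ldots : \phi_R)$ is an embedding. Shrinking $U$, we may choose a
closed embedding $U \subset \Aff^n$ whose co-ordinates include $x$, the
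$1/(x-a_i)$, the $u_{ij}$, the $\phi_i$ and $1/\phi_0$. Every irreducible
curve $Y \subset X$ meeting $U$ satisfies
\begin{equation}
\label{long}
((s-2)A_x + A_u) \cdot Y \le C_2 (\Lambda \cdot Y)/q,
\end{equation}
and the same holds over $K_\nu$ for almost all $\nu$.

Evaluating the co-ordinates at a general $f \in \Sigma$ gives a point
$P_f \in U(\F)$. These points are Zariski dense. In particular $U$ is
geometrically irreducible.

\subsection{A curve through many points}

\begin{Lemma}
\label{lem:curve}
Let $e$ be a large multiple of $4d$. For almost all $\nu$ there is a
geometrically irreducible curve $Y \subset X$ over $K$, of degree
$\la = \Lambda \cdot Y$, containing $m = \lceil C_3 e \la \rceil$ distinct
points $P_b = P_{f_b}$. Moreover there are forms $G_1, \ldots, G_{d-1}$ of
degree $e$ in the $\phi_i$, with coefficients in $\CL(3eC_1h)$, that cut out
$Y$ transversally in $U$ near each $P_b$.
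\end{Lemma}
\begin{Proof}
Let $X' \subset \PP^R$ be the image of $X$, and let $\la_0$ be its degree.
Write $e = 4da$ with $a \ge \la_0$, and put $m_0 = \la_0 a^d$.

We first show that forms of degree $e$ separate $1$-jets at $m_0$ general
points of $U$. The condition is open, so one example suffices. Take a finite
linear projection $X' \to \PP^d$, and the inverse image of a general grid of
$a^d$ points in $\Aff^d$. For each grid point there is a form of degree
$2d(a-1)$ that is non-zero there and vanishes doubly at the other grid points.
Forms of degree $2\la_0 - 1$ separate $1$-jets at the $\la_0$ points of a
fibre. Products of these forms, and a power of a general linear form, give
what is required.

By density we may take the $m_0$ points to be of the form $P_f$. We now work
over $K$. Put $E = eC_1h$. By Proposition~\ref{prop:linsys}(i), evaluating the
monomials of degree $e$ at these points defines a map from a trivial vector
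bundle on $B$ to $\OO_B(E \cdot o)^{m_0}$. Its kernel $\KK$ has degree at least
$-m_0E$, and its Harder-Narasimhan slopes are at most $0$. So the part $\KK'$
of the Harder-Narasimhan filtration with slopes at least $-2E$ has corank at
most $m_0/2$ in $\KK$. Since $E \ge 2g$ the bundle $\KK'(3E \cdot o)$ is
globally generated.

Taking differentials maps the generic fibre of $\KK$ onto the direct sum of the
cotangent spaces of $U$ at the $m_0$ points. So for at least $m_0/2$ of the
points the generic fibre of $\KK'$ maps onto the cotangent space. General
sections $G_1, \ldots, G_{d-1}$ of $\KK'(3E \cdot o)$ then have independent
differentials at each of these points.

By B\'ezout's theorem the components of $X' \cap \{G_1 = \ldots = G_{d-1}=0\}$
through these points have total degree at most $\la_0 e^{d-1}$. So one of them,
of degree $\la$ say, contains at least $C_3 e \la$ of the points, where
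$C_3 = \frac12 (4d)^{-d}$. It is geometrically irreducible since it has a
smooth rational point. We discard any surplus points.
\end{Proof}

For large $e$ we have $m \ge 3$ and
\begin{equation}
\label{mrange}
C_3 e \la \le m \le 2C_3 e \la.
\end{equation}
The functions $f_b = x(P_b)$ are distinct, so $x$ is non-constant on $Y$.

\subsection{Models}

By a {\em model} we mean a smooth projective complex surface fibred over $B$
whose generic fibre is the normalisation of $Y$. We write $s_b$ for the
section defined by $P_b$, and $\Phi$ for the class of a fibre.

\begin{Lemma}
\label{lem:model}
For each $b$ there is a model $\YY_b$ on which $s_b^2 \ge -C_4eh$ and
\begin{equation}
\label{regular}
\text{$y - y(P_b)$ and $(y - y(P_b))\omega$ are regular in a neighbourhood
of $s_b$}
\end{equation}
for each co-ordinate $y$ of $\Aff^n$.
\end{Lemma}
\begin{Proof}
Translate the co-ordinates $y_1, \ldots, y_n$ so that $P_b$ is the origin. To
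$G_1, \ldots, G_{d-1}$ we adjoin $n-d$ members of a fixed generating set for
the ideal of $U$. We obtain equations $G_1, \ldots, G_{n-1}$ for $Y$ near the
origin, with a non-zero Jacobian minor $J \in K$ at the origin. We may assume
that $J$ is the minor omitting $y_n$.

Let $v(G_a)$ be the least valuation of a coefficient of $G_a$ in the translated
co-ordinates. For $a < d$ these coefficients lie in $\CL(4eC_1h)$, and so
$\sum_v v(G_a) \ge -4eC_1h$. For $a \ge d$ we have $\sum_v v(G_a) \ge -C'h$
by~(\ref{degphi}), where $C'$ may depend on $q$ but not on $e$. The integers
$j_v = v(J) - \sum_a v(G_a)$ are non-negative, and for large $e$ they satisfy
$\sum_v j_v \le 4deC_1h$.

Put $\gamma_v = 0$ if $j_v = 0$ and $v \notin S_0$, and put
$\gamma_v = j_v + g + 2$ otherwise. With $t$ a local parameter at $v$ we
substitute
\[ y_i = t^{\gamma_v} w_i \quad (i<n), \qquad y_n = t^{2\gamma_v} w_n. \]
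The $w_i$ are fibre co-ordinates on a vector bundle over $B$. We claim that the
closure of $Y \cap U$ in this bundle is smooth over $B$ along the zero section,
with relative co-ordinate $w_n$.

To see this, divide each $G_a$ by $t^{v(G_a)}$. The Jacobian matrix
$\mathbf J$ in $y_1, \ldots, y_{n-1}$ then has integral entries, and its
determinant has valuation $j_v$. If $\gamma_v = 0$ the claim is clear.
Otherwise we multiply the system of equations by
$t^{-\gamma_v}\mathbf J^{-1}$. It becomes
\[ w_i + t^{\gamma_v - j_v} Q_i(w_1, \ldots, w_n) = 0 \qquad (i<n), \]
where the $Q_i$ have integral coefficients and vanish at the origin. Since
$\gamma_v > j_v$ the claim follows.

Let $\YY_b$ be obtained by compactifying this surface and resolving
singularities away from the zero section. Near $s_b$ the divisor of $y_n$ is
the sum of $s_b$ and the fibres over the places $v$, with multiplicities
$2\gamma_v$. Hence $s_b^2 = -2\sum \gamma_v \ge -C_4eh$.
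Finally~(\ref{regular}) holds because the poles of $\omega$ lie in $S_0$ and
have order at most $g+2$.
\end{Proof}

Property~(\ref{regular}) is preserved by blowing up. Let $\YY$ be a model
dominating all the $\YY_b$. We replace it by a further blow up whenever this
is convenient. Let $\Gamma_b$ be the pull back to $\YY$ of the divisor $s_b$
on $\YY_b$, and let $\Gamma = \sum \Gamma_b$. By the projection formula
$\Gamma_b$ has non-negative intersection with every irreducible curve other
than $s_b$. If $N$ is a divisor with $N \cdot \Phi > 0$ then the Hodge index
theorem gives
\begin{equation}
\label{hodge}
\Big( \frac{\Gamma}{m} - \frac{N}{N \cdot \Phi} \Big)^2 \le 0.
\end{equation}

\begin{Lemma}
\label{lem:separate}
After blowing up the $\YY_b$ we may assume that no two of the $\Gamma_b$ have
a common component, and that $\Gamma^2 \ge -C_5 emh$.
\end{Lemma}
\begin{Proof}
We may assume that $(\phi_0 : \ldots : \phi_R)$ is a morphism on $\YY$. Then
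$N = -\min_i \divv(\phi_i)$ is nef, with $N \cdot \Phi = \la$, and does not
contain any $s_b$. By~(\ref{regular}) it is bounded above near $\Gamma_b$ by
$C_1h$ times the fibre over $o$. Hence $N \cdot \Gamma_b \le C_1h$.
By~(\ref{hodge}) and~(\ref{mrange}),
\[ \Gamma^2 \le 2 (m/\la) \, N \cdot \Gamma \le 4C_1C_3 \, emh. \]
With Lemma~\ref{lem:model} this gives
\[ \sum_{b \not= b'} \Gamma_b \cdot s_{b'} \le
   \sum_{b \not= b'} \Gamma_b \cdot \Gamma_{b'} \le (4C_1C_3 + C_4) \, emh. \]

We now blow up points of $s_b$ on $\YY_b$ until $s_b$ is disjoint from the
other sections. This takes at most $\sum_{b' \not= b} \Gamma_b \cdot s_{b'}$
steps, each of which lowers $s_b^2$ by $1$. The new divisors therefore satisfy
$\Gamma^2 \ge \sum \Gamma_b^2 \ge -C_5emh$.

Fix $v$, and consider the Berkovich analytic curve attached to the generic
fibre over the completion $K_v$. The points reducing to $s_b(v) \in \YY_b$
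form an open disc. It contains $P_b$ but no other $P_{b'}$, and it contains the
points corresponding to the components of $\Gamma_b$ over $v$. Each such disc
is connected and has a single boundary point. So any two are disjoint, or
nested, or cover the curve. The last two cases are impossible since $m \ge 3$.
\end{Proof}

\subsection{A logarithmic differential}
\label{sec:bog}

We use the following theorem of Bogomolov \cite{Bo}; see also
\cite[Corollary 6.9]{EV}.

\begin{Theorem}[Bogomolov]
\label{thm:bog}
Let $\Delta$ be a reduced simple normal crossings divisor on a smooth
projective complex surface $\YY$. Then no big line bundle admits a non-zero map
to $\Omega^1_{\YY}(\log \Delta)$.
\end{Theorem}

Let $\pi : \YY \to B$ be the fibration. The line bundle
$\MM = \Omega^1_B(\log S)$ is globally generated and has degree at most $2h$.
Let $\Pi$ be the least effective divisor such that every $u_{ij}\omega$ is a
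section of $\pi^*\MM(\Pi)$. Blowing up, we may assume that this last bundle is
globally generated, that $x : \YY \to \PP^1$ is a morphism, and that the
support $\Delta$ of $\Gamma + \pi^{*}S + x^{*}D$ has simple normal crossings.
We define divisor classes
\[ N' = x^* \Omega^1_{\PP^1}(\log D), \qquad N'' = \pi^*\MM + \Pi, \qquad
   H = N' - \Pi. \]
The first two are nef.

\begin{Lemma}
\label{lem:form}
\begin{enumerate}
\item There is a non-zero map
$\OO(H + \Gamma) \to \Omega^1_{\YY}(\log \Delta)$.
\item $H \cdot \Gamma \ge \kappa \eps \, m h$.
\item $H \cdot \Phi \ge -C_2\la/q$ and $H^2 \ge -C_6 \la h/q$.
\end{enumerate}
\end{Lemma}
\begin{Proof}
We first note two consequences of~(\ref{regular}), valid near $s_b$ on
$\YY_b$. Since $x - f_b$ is regular, $x$ is a morphism to $\PP^1$ there. Since
$1/(x-a_i) - 1/(f_b-a_i)$ is also regular, the ratio $(x-a_i)/(f_b-a_i)$ is a
unit there, equal to $1$ on $s_b$. Indeed we may use the first difference at
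places where $f_b - a_i$ does not vanish, and the second at places where it
does.

(i) The forms $d \log \chi_{ij}$ generate $\Omega^1_{\PP^1}(\log D)$. We send
$d \log \chi_{ij}$ to
\[ \theta_{ij} = d \log \chi_{ij} - u_{ij}\omega
   = \frac{d \log \chi_{ij}}{dx} \, \big( dx - (\partial x) \omega \big). \]
Here $\partial x$ denotes the restriction to $Y$ of this function on $U$, and
the first $d$ is the exterior derivative on $\YY$. This defines a map
$\OO(N') \to \Omega^1_\YY(\log \Delta)(\Pi)$. It is non-zero because $x$ is
non-constant on $Y$.

Let $w$ be a local equation for $s_b$ on $\YY_b$. Near $s_b$ we have
\[ \theta_{ij} = d \log \big( \chi_{ij}/\chi_{ij}(f_b) \big)
   - (u_{ij} - u_{ij}(P_b)) \omega. \]
The function $\chi_{ij}/\chi_{ij}(f_b)$ is a unit congruent to $1$ mod $w$, and
the last term is a regular form divisible by $w$. So $\theta_{ij}/w$ has at
most a logarithmic pole along $s_b$. Logarithmic forms pull back to logarithmic
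forms, and therefore $\theta_{ij}$ is a section of
$\Omega^1_\YY(\log \Delta)(-\Gamma_b)$ near $\Gamma_b$. Since the $\Gamma_b$
have no common components, (i) follows.

(ii) We have $N' \cdot \Gamma_b = (s-2)\deg f_b$. Near $s_b$ the form
$u_{ij}\omega$ differs from $d \log \chi_{ij}(f_b)$ by a regular section of
$\pi^*\MM$. So near $\Gamma_b$ the divisor $\Pi$ is the sum of the fibres over
those $v \notin S$ with $f_b(v) \in D$. By~(\ref{count}),
\[ \Pi \cdot \Gamma_b \le (s-2-\kappa) \deg f_b. \]
Hence $H \cdot \Gamma_b \ge \kappa \deg f_b \ge \kappa \eps h$.

(iii) Let $N = N' + N''$ and $\delta = N \cdot \Phi$. By~(\ref{long}) we have
$0 < \delta \le C_2\la/q$, and this gives the first inequality. The proof of
(ii) and~(\ref{degs}) show that $N \cdot \Gamma \le C_7 mh$. So
by~(\ref{hodge}), Lemma~\ref{lem:separate} and~(\ref{mrange}),
\[ N^2 \le \frac{2\delta}{m} N \cdot \Gamma - \frac{\delta^2}{m^2} \Gamma^2
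   \le 2C_7 \delta h + \frac{C_5 \delta^2 h}{C_3 \la}
   \le \frac{C_8 \la h}{q}. \]
Now $H = N' - N'' + \pi^*\MM$ with $N'$ and $N''$ nef. Therefore
\[ H^2 \ge -2N' \cdot N'' - 2\delta \deg \MM \ge -N^2 - 4\delta h, \]
which gives the second inequality.
\end{Proof}

\begin{ProofOf}{Theorem~\ref{thm:main}}
Let $\tau = \kappa\eps/(C_5 e)$. For large $e$ we have $\tau \le 1$. By
Lemmas~\ref{lem:separate} and~\ref{lem:form}, and~(\ref{mrange}),
\begin{align*}
(H + \tau \Gamma) \cdot \Phi & \ge
   \Big( \frac{\kappa \eps C_3}{C_5} - \frac{C_2}{q} \Big) \la, \\
(H + \tau \Gamma)^2 & \ge - \frac{C_6 \la h}{q} + 2 \tau \kappa \eps m h
   - \tau^2 C_5 e m h \ge
   \Big( \frac{\kappa^2 \eps^2 C_3}{C_5} - \frac{C_6}{q} \Big) \la h.
\end{align*}
The constants do not depend on $q$, so for large $q$ both right hand sides are
positive. Then $H + \tau\Gamma$ is big, and hence so is $H + \Gamma$. By
Lemma~\ref{lem:form}(i) this contradicts Theorem~\ref{thm:bog}.
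\end{ProofOf}

\section{Elliptic curves}
\label{sec:ell}

For the first two theorems we take $D = \{0, 1728, \infty\}$ with
multiplicities $3$, $2$ and $7$. Then $\kappa = 1/42$.

Let $E/K$ be non-isotrivial with $j$-invariant $j$. The local monodromy at a
place $v$ is given, up to sign, by the following standard table.
\[ \renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
\text{Condition} & \text{Kodaira symbol} & \text{Monodromy mod } \pm 1 \\ \hline
v(j) = -r < 0 & {\rm I}_r, \, {\rm I}_r^* &
   (\begin{smallmatrix} 1 & r \\ 0 & 1 \end{smallmatrix}) \\
v(j) > 0, \,\, 3 \nmid v(j) & {\rm II}, \, {\rm IV}, \, {\rm IV}^*, \, {\rm II}^*
   & \text{order } 3 \\
v(j-1728) > 0 \text{ and odd} & {\rm III}, \, {\rm III}^* & \text{order } 2 \\
\text{otherwise} & {\rm I}_0, \, {\rm I}_0^* & \text{trivial}
\end{array} \]

\begin{ProofOf}{Theorem~\ref{thm:cond}}
Let $E$ be as in (ii). It has good reduction outside $S$, so $j$ is admissible.
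It has no fibre of type ${\rm I}_0^*$, so $j(v) \in D$ for every $v \in S$.
Therefore $3 \deg j \ge |S|$, and Theorem~\ref{thm:main} applies with
$\eps = 1/3$. This proves (ii).

Two semistable curves with the same non-constant $j$-invariant differ by an
everywhere unramified quadratic twist. There are $2^{2g}$ such twists, so (i)
follows from (ii) after increasing the constant.
\end{ProofOf}

\begin{ProofOf}{Theorem~\ref{thm:cong}}
Let $S$ be the set of places at which $E$ falls in one of the first three rows
of the table. This set does not depend on $n$. The function $j$ has no poles
outside $S$, so we may apply Lemma~\ref{lem:rigid}(i) with multiplicities
$3,2,m_3$ and let $m_3 \to \infty$. This gives
\[ \deg j \le 6(2g-2+|S|). \]

Let $E'$ be non-isotrivial, with $j$-invariant $j'$, and $n$-congruent to $E$
for some $n \ge 7$. Inertia at $v$ acts on the $n$-torsion through $\pm 1$ if
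and only if we are in the last row of the table, or in the first row with
$n \mid r$. This condition holds for $E$ if and only if it holds for $E'$.

It holds at every $v \notin S$, and so $j'$ is admissible. It holds at no more
than $(\deg j)/7$ places of $S$. It therefore fails at no fewer than
$(|S| - 12g)/7$ places, and at each of these $j'(v) \in D$. Hence
\[ |S| \le 21 \deg j' + 12 g \le (21 + 12g) \deg j'. \]
We apply Theorem~\ref{thm:main} with $\eps = 1/(21+12g)$. Since $S$, $\eps$ and
the multiplicities are independent of $n$, the bound covers all $n \ge 7$ at
once.
\end{ProofOf}

\begin{ProofOf}{Theorem~\ref{thm:abc}}
Let $S \subset \PP^1$ consist of the given roots and $\infty$. The function
$f = a/c$ determines the triple up to scaling. It is admissible for
$D = \{0,1,\infty\}$ with multiplicities $4,4,4$, and
$|S| \le 3 \deg f + 1 \le 4 \deg f$. So Theorem~\ref{thm:main} applies with
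$\eps = 1/4$.
\end{ProofOf}

\section{Examples}
\label{sec:ex}

\begin{Example}
Let $B = \PP^1$. Any three points of $S$ are sent to $0,1,\infty$ by a function
$f$ of degree $1$. So the lower bound on the degree cannot be dropped from
Theorem~\ref{thm:main}. A suitable quadratic twist of $y^2 = x(x-1)(x-f)$ has
fibres of type ${\rm I}_0^*$ at the remaining points of $S$, and has $S$ as its
set of bad places. This gives $\binom{|S|}{3}$ different $j$-invariants. So the
condition on fibres of type ${\rm I}_0^*$ cannot be dropped from
Theorem~\ref{thm:cond}(ii).
\end{Example}

\begin{Example}
For $n \le 5$ the families in \cite{RS}, \cite{Si} give infinitely many
$j$-invariants of curves $n$-congruent to $E$. For $n = 7,9,11$ the pairs over
$\Q(T)$ in \cite{F} are not isogenous, and by substituting rational functions
for $T$ we obtain such pairs with arbitrarily many bad places. So in
Theorem~\ref{thm:cong} some lower bound on $n$ is needed, and the curves counted
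need not be isogenous to $E$.
\end{Example}

\begin{Example}
In characteristic $p$ the Frobenius twists of a non-isotrivial semistable
elliptic curve have distinct $j$-invariants. They all have the same conductor,
and they are $n$-congruent for every $n$ prime to $p$. So
Theorems~\ref{thm:cond} and~\ref{thm:cong}, as stated, fail in positive
characteristic.
\end{Example}

\end{document}
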